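# A gluing theorem for the full knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** To an oriented tangle in a ball, with any number of ends, we associate a finitely generated curved complex over an explicit strands algebra with coefficients in $\mathbb F_2[U,V]$. We prove that it is a tangle invariant. We also prove that the morphism complex between two such invariants recovers the full knot Floer complex of the glued knot, without the relation $UV=0$. This gives a crossing-by-crossing algorithm for $CFK^\infty$.

## 1. Introduction

Put $\mathbb F=\mathbb F_2$ and $R=\mathbb F[U,V]$. For an oriented link $L\subset S^3$, let $CFL(L)$ be the link Floer complex over $R$, with one basepoint of weight $U$ and one of weight $V$ on each component. For a knot this is the full knot Floer complex, equivalent to $CFK^\infty$.

### Previous results

Grid diagrams compute $CFL(L)$ globally, using $N!$ generators for a grid of size $N$ [MOS]. The known theories that cut a knot into tangles recover only specializations.

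* The bordered theory of Ozsváth and Szabó computes the complex over $R/(UV)$ [OS1, OS2, OS3].
* The tangle Floer homology of Petkova and Vértesi blocks one of the two kinds of basepoints. Its invariance is proved with both kinds blocked [PV].
* Zibrowius defines a minus invariant for four-ended tangles. Apart from certain closures, his gluing theorem is for the hat version [Zi].

The unspecialized bordered constructions in [LOT2, Ze] concern torus boundary.

Ozsváth and Szabó introduced the pong algebra "with an eye towards constructing a knot invariant over $\mathbb Z[u,v]$" [OS4]. Their planar-graph model for the weighted deformation of $\mathcal C(m,1)$ [OS5] continues this program. Those papers construct algebras, but not tangle invariants or a pairing theorem for $UV\neq0$. We construct both, over $\mathbb F$.

### Results

Fix $2n\ge2$ ordered points on a circle. Give them weights $U$ or $V$ according as the tangle enters or leaves the ball there. Section 2 defines a dg category of $n-1$ strands on a cylinder, with a central curvature element.

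A Morse diagram of a tangle $T$ gives annular grids $H$ *presenting* $T$ (Section 7). Counting rectangles in $H$ gives a finitely generated curved complex $D(H)$ (Section 5). Write $e(H)$ for the number of inner columns of $H$. Let $W$ be the two-dimensional vector space familiar from grid homology. Powers of $W$ are tensor powers.

**Theorem A.**

1. *(Invariance.)* If $H$ and $H'$ present isotopic tangles, then
$$D(H)\otimes W^{e(H')}\simeq D(H')\otimes W^{e(H)}.$$
Write $D(T)$ for the resulting equivalence class.
2. *(Locality.)* If $T'$ is obtained from $T$ by attaching a cup, a cap or a crossing, then $D(T')$ is determined by $D(T)$ and the attached piece.
3. *(Gluing.)* Let $H_1,H_2$ present tangles $T_1,T_2$ with the same $2n$ oriented endpoints. Let $\overline{T}_1$ be the reversed mirror of $T_1$, and suppose $L=\overline T_1\cup T_2$ has $\ell$ components. Then, as relatively bigraded complexes over $\mathbb F[U,V]$,
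$$\operatorname{Mor}(D(H_1),D(H_2))\simeq CFL(L)\otimes W^{\,e(H_1)+e(H_2)+n-\ell}.$$

The factors of $W$ lose no information, by Lemma 2.1.

**Theorem B.** Attaching a crossing is computed by an explicit operation on curved complexes that at most triples the number of generators. Let $L$ be the $\ell$-component plat closure of a $2n$-strand braid with $c$ crossings. Processing one crossing at a time produces a free $R$-complex of rank at most $3^c\,n!$ that is homotopy equivalent to $CFL(L)\otimes W^{n-\ell}$.

Our algebra is a cylindrical relative of the pong algebra. Such algebras appear in [MR, ALR], and our curvature plays the role of the operations $\mu_0^w$ in [OS5]. For $n=2$ and $U=V=0$ we recover the peculiar algebra of [Zi]. The idea of slicing grid diagrams comes from [LOT1]. We do not treat integer coefficients or absolute gradings.

The proof rests on two facts. Absorbing an endpoint into an end of the cylinder is fully faithful (Proposition 4.3). Removing a strand is the quotient by one central element (Lemma 3.1(d)), much as in Knörrer periodicity. Together with one destabilization lemma, these facts make cups adjoint to caps and imply all the tangle relations.

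### Conventions and quoted facts

Put $\lambda=UV$, $\mathfrak m=(U,V)$ and $\mathbf 1=(1,1)$. Gradings lie in $\mathbb R^2$, with $\deg U=(-2,0)$ and $\deg V=(0,-2)$. Differentials have degree $-\mathbf 1$. The average of the two gradings is written $|\cdot|$. The symbol $\simeq$ means homotopy equivalence up to an overall shift. Set
$$W=\mathbb F_{(0,0)}\oplus\mathbb F_{(-1,1)},\qquad W_0=\mathbb F_{(0,0)}\oplus\mathbb F_{(-1,-1)}.$$
Since $R$ has finite global dimension, a quasi-isomorphism of free $R$-complexes is a homotopy equivalence.

We use three standard facts.

**(G1)** Give the squares of a toroidal grid arbitrary commuting weights, and count each empty rectangle with the product of the weights it covers. Then $\partial^2$ is the sum of the weights of all rows and all columns. Indeed, composite domains cancel in pairs except for the thin annuli [OSS, §4.6].

**(G2)** Suppose a grid of size $N$ represents an $\ell$-component link $L$. Give the $O$-markings weight $U$ and the $X$-markings weight $V$. The resulting complex is homotopy equivalent to $CFL(L)\otimes W^{N-\ell}$, and it has nonzero homology at $U=V=1$ [MOS; OSS, Ch. 13–14].

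**(T)** Morse diagrams of isotopic oriented tangles are related by the following moves, taken with all orientations [FY, Tu]: commuting distant pieces, cancelling a zigzag, Reidemeister II and III, sliding a strand over or under a cap, and untwisting a cap.

## 2. The curved strands category

A *configuration* is a $k$-element subset $x\subset\mathbb R/\mathbb Z$, with preimage $\tilde x\subset\mathbb R$. A *diagram* $f\colon x\to y$ is a bijection $\tilde x\to\tilde y$ commuting with integer translations. It has $k$ strands, with displacements $\nu_a=f(a)-a$. Put $\nu(f)=\sum_a\nu_a$.

A *crossing* is a pair $a<b$ with $f(a)>f(b)$, up to translation. We then say that $a$ *overtakes* $b$. The number of crossings is $\operatorname{cr}(f)$. A strand is *free* if no strand overtakes it. A strand of maximal displacement is free.

Let $\mathcal N$ be the usual nilCoxeter dg category spanned over $\mathbb F$ by diagrams. The product $g\cdot f$ is the composite if crossing numbers add, and is zero otherwise. The differential $df$ is the sum of the resolutions $f'$ of one crossing that satisfy $\operatorname{cr}(f')=\operatorname{cr}(f)-1$. This category is generated by crossingless diagrams and simple crossings $\psi$, and $d\psi=1$.

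Let $P\subset\mathbb R/\mathbb Z$ be a finite set with commuting weights $v_p$. The components of its complement are *gaps*. For a fixed lift of $p$, put
$$u_p^+(f)=\#\{a:a<p<f(a)\},\qquad u_p^-(f)=\#\{a:f(a)<p<a\}.$$
The difference $u_p^+-u_p^-$ is additive under composition and depends only on $x$, $y$ and $\nu(f)$.

The dg category $\mathcal A$ has as objects the configurations avoiding $P$. Its morphism spaces have bases $[f]$, with
$$[g][f]=\prod_p v_p^{u_p^\pm(g)+u_p^\pm(f)-u_p^\pm(gf)}[g\cdot f],\qquad d[f]=\sum_{f'}\prod_p v_p^{u_p^\pm(f)-u_p^\pm(f')}[f'].$$
The two choices of sign give the same formulas. For indeterminate weights, each of the maps
$$[f]\mapsto\prod_p v_p^{u_p^\pm(f)}\,f\tag{2.1}$$
embeds $\mathcal A$ in $\mathcal N\otimes\mathbb F[v_p]$. So identities may be checked in $\mathcal N$. We erase points of weight $1$. The category depends only on the cyclic order of the weighted points.

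Let $\xi_a^\pm$ move $a$ by $\pm1$ and fix the other points. Put $\Omega_\pm=\sum_{a\in x}[\xi_a^\pm]$. In $\mathcal N$,
$$\Omega_+f=f\Omega_+=\sum_{a\text{ free}}f^{(a)},\tag{2.2}$$
where $f^{(a)}$ lengthens the strand $a$ by one turn. Also $d\Omega_+=0$, because each term occurs twice. By reflection, $\Omega_-$ is also a central cycle.

A *datum* consists of $k$, $P$ and monomials $v_p,w_+,w_-\in R$ with $w_+w_-\prod v_p=\lambda^{k+1}$. It is *bounded* if $w_\pm\in\{1,U,V\}$. Grade $\mathcal A$ by
$$\deg[f]=\operatorname{cr}(f)\mathbf 1+\tfrac12\sum_p(u_p^++u_p^-)(f)\deg v_p+\tfrac12\nu(f)(\deg w_--\deg w_+).\tag{2.3}$$
The *curvature*, of degree $-2\cdot\mathbf 1$, is
$$\omega=w_+\Omega_++w_-\Omega_-+(k+1)\lambda\quad(k\geq1),\qquad \omega=0\quad(k=0).$$
Theorem A uses $w_\pm=1$ and $k=n-1$.

A *curved complex*, or type D structure, is a finite sum $X$ of shifted objects with an endomorphism $\delta$ of degree $-\mathbf 1$ such that $d\delta+\delta^2=\omega$. The morphism space $\operatorname{Mor}(X,Y)$ is an ordinary free $R$-complex, with differential $\partial\phi=d\phi+\delta_Y\phi+\phi\delta_X$. For $k=0$, curved complexes are just finitely generated free $R$-complexes.

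**Lemma 2.1.** Suppose the datum is bounded.

(a) In each morphism space, only finitely many elements $U^iV^j[f]$ have $|\cdot|$ above a given constant.

(b) Let $X,Y$ be curved complexes or homotopy summands of curved complexes. Let $F\ne0$ be a finite-dimensional bigraded vector space. If $X\otimes F\simeq Y\otimes F$, then $X\simeq Y$.

*Proof.* Let $\Lambda$ be the sum of the absolute values of the displacements of $f$. Then $\operatorname{cr}(f)\le(k-1)\Lambda+O(1)$ and $u_p^++u_p^-=\Lambda+O(1)$. Formula (2.3) gives $|[f]|\le-\Lambda+O(1)$, which proves (a).

Hence the homotopy category has finite-dimensional Hom spaces, and its idempotent completion is Krull–Schmidt. By (a), no nonzero object is isomorphic to a nontrivial shift of itself. The split Grothendieck group is therefore free over the domain $\mathbb Z[\mathbb R^2]$. This proves (b). ∎

## 3. Two functors

**Merging.** Suppose $v_p=c\,v_p'$. The map
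$$\mathsf m^\pm_{p,c}[f]=c^{u_p^\pm(f)}[f]$$
is a dg functor to the category with weight $v_p'$ at $p$. Under (2.1) it is an inclusion. It preserves the curvature if we replace $w_\pm$ by $cw_\pm$. When $c=v_p$ we write $\mathsf m_p^\pm$, and the point $p$ disappears.

**Removing a strand.** Let $k\geq1$. Define
$$\mathsf E x=\bigoplus_{a\in x}(x\setminus a),\qquad \mathsf E[f]=\sum_{a\text{ free}}\ \prod_p v_p^{u_p^-(a)}\,[f\setminus a].$$
Here $f\setminus a\colon x\setminus a\to y\setminus f(a)$ omits the strand $a$, and $u_p^\pm(a)$ is the contribution of that strand to $u_p^\pm(f)$.

For $b\neq a$, let $\rho_{ba}\colon x\setminus a\to x\setminus b$ move $b$ up to $a$ by less than a turn. Put $\theta=\sum[\rho_{ba}]$. Write $1_a$ for the identity of the summand $x\setminus a$.

**Lemma 3.1.**

(a) $\mathsf E$ is multiplicative, and $\mathsf E(d\phi)=d\mathsf E(\phi)+\theta\mathsf E(\phi)+\mathsf E(\phi)\theta$.

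(b) $d\theta+\theta^2=\Omega_+$.

(c) $\mathsf E[\xi_a^+]=1_a$, so $\mathsf E\Omega_+=1$. Moreover $\mathsf E\Omega_-=\Omega_-$ if $k\ge2$, and $\mathsf E\Omega_-=\prod v_p$ if $k=1$.

(d) The following sequence is exact:
$$0\to\operatorname{Hom}(x,y)\xrightarrow{\ \Omega_++1\ }\operatorname{Hom}(x,y)\xrightarrow{\ \mathsf E\ }\operatorname{Hom}(\mathsf Ex,\mathsf Ey)\to0 .$$

*Proof.* By (2.1) with the minus sign, we may check (a) and (b) in $\mathcal N$.

(a) A strand is free in a nonzero product exactly when it is free in both factors. A strand that is free in both factors creates no double crossing. This gives multiplicativity.

It remains to check the formula on generators. Crossingless diagrams commute with $\theta$. Let $\psi$ exchange adjacent points $a<b$. Then $\mathsf E\psi=\gamma+\sum_{c\ne a,b}\psi_c$. Here $\psi_c$ is the crossing on $x\setminus c$, and $\gamma\colon x\setminus a\to x\setminus b$ moves $b$ down to $a$. For distinct $c,c'\notin\{a,b\}$, the products occurring in $\theta\,\mathsf E\psi+\mathsf E\psi\,\theta$ are
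$$\rho_{ab}\gamma=1_a,\qquad\gamma\rho_{ab}=1_b,\qquad\psi_c\rho_{cb}=\rho_{ac}\psi_c=0,$$
$$\rho_{cc'}\psi_{c'}=\psi_c\rho_{cc'},\qquad\rho_{cb}\gamma=\psi_c\rho_{ca},\qquad\rho_{bc}\psi_c=\gamma\rho_{ac}.$$
Their sum is $1_a+1_b$. Adding $d\mathsf E\psi=\sum_c1_c$ gives $1$, as required.

(b) We have $\rho_{ac}\rho_{ca}=\xi_c^+$. For $b\ne a$, the product $\rho_{bc}\rho_{ca}$ is a term of $d\rho_{ba}$ if $c$ lies on the upward arc from $b$ to $a$. Otherwise it has a double crossing. Every term of $d\rho_{ba}$ arises once in this way.

(c) This follows directly from the definition.

(d) The map $\Omega_++1$ is injective because $\Omega_+$ raises $\nu$ by one. Call $f$ *dominant* if some strand $a$ moves upward and overtakes all the others. In that case $\mathsf E[f]=[f\setminus a]$ and $\Omega_+[f]=[f^{(a)}]$.

Each basis element of the target is the image of a dominant diagram. Any two dominant diagrams with the same image are congruent modulo $\Omega_++1$. Finally, by (2.2), $\Omega_+^j[f]$ is a combination of dominant diagrams for every $f$ and all large $j$. This proves exactness. ∎

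Suppose $w_+=\lambda$. By the lemma,
$$\mathsf E^+(X,\delta)=(\mathsf EX,\ \mathsf E\delta+\theta)$$
is a dg functor to curved complexes over the datum with $k-1$ strands and $w_+=1$. Reflecting the circle gives $\mathsf E^-$.

**Gradings.** These functors preserve degrees after suitable shifts of objects. To see this, write $\equiv$ for equality modulo a difference $\varphi(\text{source})-\varphi(\text{target})$. Taking fractional parts shows that $u_p^+(a)-u_p^-(a)\equiv\nu_a$. Likewise, the number of crossings on a free strand $a$ is $\equiv k\nu_a-\nu(f)$.

So $\mathsf m^+_{p,c}$ changes (2.3) by $\frac12(u_p^+-u_p^--\nu)\deg c\equiv0$. The functor $\mathsf E$ changes it by
$$\equiv-k\nu_a\mathbf 1-\tfrac12\nu_a\deg\Big(w_-\prod v_p\Big)=0.$$
The entries of $\theta$ have degree $-\mathbf 1$, since $\mathsf E(d[\xi_a^+])=\theta1_a+1_a\theta$.

## 4. Merging is fully faithful

For $k\ge1$, let $J(t,k)\subset\mathcal N(x,x)$ be the subcomplex spanned by the diagrams with all $\nu_a\ge0$ and $\nu(f)=t$.

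**Lemma 4.1.** The complex $J(t,k)$ lies in crossing numbers at most $t(k-1)$. Its homology is one-dimensional, spanned by $\Omega_+^t$ in that top degree.

*Proof.* We induct on $t$. The case $t=0$ is clear.

For $t\geq1$, let $S\neq\emptyset$ be the set of moving points of $f$. Let $\sigma_S$ move each point of $S$ to the next point of $S$. Then $f|_S=\sigma_Sg$ for a unique diagram $g\in J(t-1,\#S)$. Each fixed point is crossed $t$ times, so
$$\operatorname{cr}(f)=\operatorname{cr}(g)+t(k-\#S).$$
This gives the degree bound.

Write $d=d_0+d_1$, where $d_0$ resolves crossings of moving strands and $d_1$ resolves crossings with a fixed strand. The map $d_0$ preserves $S$, and $d_1$ adds one point to $S$. By induction, the $d_0$-homology has one generator $e_S=\sigma_S\Omega_+^{t-1}$ for each $S$. It lies in degree $t(k-1)-\#S+1$, and it is the only nonzero $d_0$-cycle of that degree with moving set $S$.

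The $(S\cup j)$-component of $d_1e_S$ is therefore $0$ or $e_{S\cup j}$. Take a term of $e_{S\cup j}$. It is a resolution of exactly one diagram fixing $j$, obtained by joining the strands into and out of $j$. That diagram is a term of $e_S$. Thus $d_1e_S=\sum_{j\notin S}e_{S\cup j}$.

This is the cochain complex of a simplex. Its homology is spanned by $\sum_ae_{\{a\}}=\Omega_+^t$. ∎

Fix $r\in P$. All weights $v_p$ lie in $\mathfrak m$, so each $u_p^\pm$ is a grading on $\mathcal A/\mathfrak m$. Let $I_j\subset\mathcal A/\mathfrak m$ be the dg ideal spanned by the diagrams with $u_r^+\geq j$.

**Lemma 4.2.** For $j\ge1$, the map $\Omega_+\colon I_j(x,y)\to I_{j+1}(x,y)$ is a quasi-isomorphism.

*Proof.* If $x$ or $y$ has two points in one gap, its identity is $d[\psi]$, and both complexes are acyclic. Otherwise we may place every point at the midpoint of its gap.

Filter by the sum of the squared lengths of the downward strands. This filtration is finite in each multidegree $(u_p^\pm)$. Resolving a crossing between an upward and a downward strand lowers some $u_p^+$, so gives zero. Any other resolution involving a downward strand lowers the filtration.

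In (2.2), lengthening a downward strand gives zero modulo $\mathfrak m$. Also, a downward strand never overtakes a non-downward strand.

The associated graded map is therefore a direct sum over the possible downward parts. Each summand consists of the diagrams $f\colon x'\to y'$ on the remaining points with $f(a)\ge a$, with $d$ and $\Omega_+$ as in $\mathcal N$. The summands with $x'=\emptyset$ do not meet $I_j$.

Let $\eta(a)$ be the first point of $\tilde y'$ at or above $a$. The condition on $f$ is $f\geq\eta$. There are two cases.

* Suppose $\eta(a)=\eta(a')$ for consecutive points $a,a'$. Right multiplication by their simple crossing preserves the summand and its $u_r^+$-grading. So it contracts both complexes.
* Otherwise $\eta$ is a crossingless diagram with $u_r^+(\eta)\le1$. The summand is $\bigoplus_{t\ge0}\eta\cdot J(t,\#x')$, with $u_r^+=t+u_r^+(\eta)$. Since $j-u_r^+(\eta)\ge0$, Lemma 4.1 applies. ∎

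**Proposition 4.3.** Suppose the datum is bounded and $v_r\in\{U,V\}$. Let $X,Y$ be curved complexes. Suppose that, modulo $\mathfrak m$, one of them has an endomorphism $h$ with entries in $I_1$ and $\partial h=\Omega_+$. Then
$$\mathsf m_r^+\colon\operatorname{Mor}(X,Y)\to\operatorname{Mor}(\mathsf m_r^+X,\mathsf m_r^+Y)$$
is a quasi-isomorphism. The hypothesis always holds when $w_+=1$.

*Proof.* When $w_+=1$, apply the derivation $[f]\mapsto u_r^+(f)[f]$ of $\mathcal A/\mathfrak m$ to the equation $d\delta+\delta^2=\omega$. The image $h$ of $\delta$ has the required properties.

Let $M_j$ be the complex of morphisms $X\to Y$ with entries in $I_j$, for $j\ge1$. We first show that the cone of $\Omega_+\colon M_j\to M_{j+1}$ is acyclic.

Grade this cone by crossing number, with the source shifted by $k$. The part $\partial_0$ of its differential coming from $d$ and $\Omega_+$ lowers this grading by one, and is acyclic by Lemma 4.2. The terms coming from $\delta_X$ and $\delta_Y$ do not lower it. So the lowest component of a homogeneous cycle is a $\partial_0$-boundary. We can remove it by adding a boundary, at the cost of higher components. This process stops by Lemma 2.1(a).

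On the other hand, composition with $h$ is a null-homotopy of $\Omega_+\colon M_j\to M_{j+1}$. Hence $M_j$ is acyclic for every $j\geq1$.

Now regard $\mathcal A$ as a subcategory of the target category $\mathcal A'$. Then $\mathcal A'$ has basis $v_r^{-u_r^+(f)}[f]$. The dg bimodules $F_j=\mathcal A'\cap v_r^{-j}\mathcal A$ exhaust $\mathcal A'$, and $F_0=\mathcal A$. Multiplication by $v_r^j$ identifies $F_j/F_{j-1}$ with the ideal $\{u_r^+\ge j\}$ of $\mathcal A/v_r$.

The morphism complex with entries in this ideal is free over the polynomial ring $R/v_r$ and is bounded above. Its reduction modulo $\mathfrak m$ is $M_j$. By graded Nakayama it is acyclic. So the cokernel of the injective map $\mathsf m_r^+$ is acyclic. ∎

## 5. Annular grids

An *annular grid* $H$ is the annulus $[0,1]\times\mathbb R/\mathbb Z$ with $N$ horizontal *lines* avoiding $P$ and $m$ vertical *circles*, where $1\le m\le N$. These cut it into $N$ rows, $e(H)=m-1$ inner columns and two boundary columns.

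Every square has a weight. The weight of a column is the product of the weights of its squares. The weight of a row also includes the weights $v_p$ of the points of $P$ in that row. Let $w_+$ and $w_-$ be the weights of the left and right boundary columns, and put $k=N-m$.

The grid is *balanced* if all weights are monomials in $R$ and every row and inner column has weight $\lambda$. A balanced grid determines a datum.

A *state* chooses one intersection point on each circle, using distinct lines. Its $k$ vacant lines form a configuration. Let $D(H)$ be the sum of these configurations over all states.

To define $\delta$, take lines $b<a<b+1$ and the band between them. Consider the following regions in that band.

| Type | Lines | Region | Label |
|---|---|---|---|
| 1 | both occupied, the point on $b$ further left | between the two points | $1$ |
| 2 | both occupied, the point on $b$ further right, no vacant line between them | outside the two points | $\prod_{b<p<a}v_p$ |
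| 3 | only $a$ occupied | left of the point | $b$ moves up to $a$ |
| 4 | only $b$ occupied | right of the point | $a$ moves down to $b$ |
| 5 | both vacant | the whole band | $a$ and $b$ are exchanged |

A region contributes if its interior contains no point of the state. Its contribution is its label times the weights of the squares it covers. Its target is the state with the roles of the lines $a$ and $b$ exchanged.

When $k=0$, glue the two boundary columns into one and absorb the $v_p$ into that column. Then $D(H)$ is the toroidal grid complex.

**Lemma 5.1.**

(a) The functor $\mathsf m^+_{p,c}$ moves the factor $c$ from $v_p$ to the left boundary square of the row of $p$. The formula for $\mathsf E^+$ adds a circle at the far left, with a new boundary column of weight $1$. The functors $\mathsf m^-$ and $\mathsf E^-$ do the same on the right.

(b) For arbitrary weights and $k\geq1$,
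$$d\delta+\delta^2=w_+\Omega_++w_-\Omega_-+\sum(\text{row weights})+\sum(\text{inner column weights}).$$
For $k=0$, replace the first two terms by $w_+w_-\prod v_p$.

*Proof.* (a) The claim about $\mathsf m^+$ follows from the table. For $\mathsf E^+$, the summand $x\setminus c$ puts the new point on line $c$.

Terms of types 1 and 2 persist. So do the other terms when $c$ is outside the closed band. When $c$ is strictly inside the band, types 3 and 5 vanish because $c$ is overtaken, while type 4 persists. This agrees with the emptiness condition.

When $c=b$, type 3 becomes type 1 and type 5 becomes type 4. When $c=a$, type 5 vanishes, and type 4 becomes type 2 exactly when no vacant line intervenes. Finally, $\theta$ supplies the type 3 terms at the new point. This accounts for every region. Rotating the annulus by $180^\circ$ gives the claims on the right.

(b) The case $k=0$ is (G1). We induct on $k$, using indeterminate weights and one point of $P$ in each row. Write $v_p=c_pv'_p$ and put $\mathsf F=\mathsf E\circ\prod_p\mathsf m^+_{p,c_p}$. By (a), Lemma 3.1 and induction, $\mathsf F$ kills the difference of the two sides.

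It remains to see that $\mathsf F$ is injective. Every diagram has a free strand $a$. In the corresponding term of its image, the exponent of $c_p$ minus that of $v_p'$ is
$$u_p^+(f\setminus a)+u_p^+(a)-u_p^-(a).$$
This determines the deleted strand, and hence $f$ and its monomial coefficient. So distinct basis elements have disjoint, nonempty sets of terms. ∎

Let $G_N$ be a balanced grid with one circle and all squares of weight $1$. The generators of $D_N=D(G_N)$ are the configurations $x_j$ of all lines but the $j$-th. The terms of $D_N$ are *chords* (types 3 and 4) and *exchanges* (type 5). All have degree $-\mathbf 1$.

Every balanced grid is built from some $G_N$ by the operations in Lemma 5.1(a), using an auxiliary point in each row to carry the weights of its squares. Hence $D(H)$ is a graded curved complex. Its grading is unique up to shift, because the terms of $\delta$ connect all states.

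**Lemma 5.2.** For the datum of $G_N$, every diagram $f\colon x_i\to x_j$ has degree $-t\mathbf 1$ with $t\ge0$ an integer. If $t=0$, then $f$ is an identity. If $t=1$, then $f$ is a term of $D_N$. No proper subsum of the terms of $D_N$ satisfies $d\delta+\delta^2=\omega$ modulo $\mathfrak m$.

*Proof.* Rescale so that the lines lift to $\mathbb Z$, with period $N$. Give an upward strand $a$ the *slots* $a+1,\dots,f(a)$. Give a downward strand $b$ the slots $f(b)+1,\dots,b$.

Assign a crossing $a<b$ to slot $b$ of strand $a$ if $b\le f(a)$, and to slot $f(a)$ of strand $b$ otherwise. This assignment is injective. By (2.3), $t$ is the number of unused slots.

The following slots are never used:

* slot $b$ of a downward strand $b$;
* slots of a downward strand that are congruent to $j$;
* slots of an upward strand $a$ that are congruent to $i$ or to $a$.

So $t$ is at least the number of downward strands. By reflection it is also at least the number of upward strands. This settles the case $t=0$.

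Let $t=1$. If only one strand moves, it has length less than $N$, so it is a chord. Otherwise there is one upward strand $a$, with no unused slot, and one downward strand $b$. We may then take $b=f(a)$, and $[a,b]$ contains no lift of $i$. If $f(b)\equiv i$, then $j\equiv a$, and $a$ is a second unused slot. Hence $f(b)\equiv a$ and $j=i$. This forces $f(b)=a$, so $f$ is an exchange.

For the last claim, note that modulo $\mathfrak m$ the term $\xi_a^\pm$ of $\omega$ on $x_j$ arises in only one way: from the chord taking $a$ to $j$, followed by the chord completing the turn. So all chords occur.

Now take $j-N<b<a<j$, and consider the diagram $b\mapsto j$, $a\mapsto b$ on $x_j$. It does not occur in $\omega$ or in the differential of a term. Counting the hole as a strand, it is a 3-cycle, so it has three factorizations into two transpositions. One is a product of two chords. One is the exchange of $b$ and $a$ followed by a chord. The third requires an exchange across the hole, which is not a term. So all exchanges occur. ∎

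**Lemma 5.3 (destabilization).** Suppose an inner column of a balanced grid $H$ has two adjacent squares of weights $c,c'$ with $cc'=\lambda$. Form $H'$ by collapsing this column and erasing the line between those two squares, multiplying the weights of squares that merge.

(a) If $\{c,c'\}=\{U,V\}$, then $D(H)\simeq D(H')\otimes W$.

(b) If $\{c,c'\}=\{\lambda,1\}$, then $D(H)\simeq D(H')\otimes W_0$.

*Proof.* All other columns can be added by the dg functors of Lemma 5.1(a). So we may assume that $H$ has two circles and $w_\pm=1$. Then $H'=G_N$. In this case (b) follows from (a) by the substitution $U\mapsto\lambda$, $V\mapsto1$, which sends degree $(i,j)$ to $(i,i)$.

For (a), number the lines $0,\dots,N$, where $0$ is the erased line. A state is a pair $(i,j)$, listing the lines used by the left and right circles. For $1\le b<a\le N$, there is a type 1 term $(b,a)\to(a,b)$ with coefficient $1$.

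All other terms lie in the ideal generated by $\mathfrak m$ and the diagrams that pass a point of $P$. By Lemma 2.1(a), high powers of this ideal vanish in any fixed degree. So the block of $\delta$ from these states $(b,a)$ to these states $(a,b)$ is invertible. Cancel it by Gaussian elimination.

The remaining generators are $y_j=(0,j)$ and $y_j'=(j,0)$, for $1\le j\le N$. Both have configuration $x_j$. The short chords show that all $y_j$ have one degree and all $y_j'$ have one degree. The square from $y_1$ to $y_1'$ shows that these two degrees differ by $\pm(1,-1)$.

By Lemma 5.2, the two diagonal blocks of the reduced differential are subsums of that of $D_N$. The off-diagonal entries are multiples of identities by $U$ in one direction and by $V$ in the other. Reducing modulo $\mathfrak m$, Lemma 5.2 shows that both diagonal blocks equal $D_N$.

The off-diagonal blocks commute with the chords, so they are $\alpha U\cdot\mathrm{id}$ and $\beta V\cdot\mathrm{id}$ with $\alpha,\beta\in\mathbb F$. The structure equation gives $\alpha\beta=0$.

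If $\alpha$ or $\beta$ were nonzero, then $U$ or $V$ would be null-homotopic on $D(H)$. The same would hold after adding columns to complete $H$ to a grid diagram of a link. This contradicts (G2). So $\alpha=\beta=0$. ∎

## 6. Cups are adjoint to caps

Let $H$ be a balanced grid. Form $H^\cup$ by doubling one line, giving the squares of the new row weight $1$, and placing in that row two new points $r,s$ with $\{v_r,v_s\}=\{U,V\}$. When $w_\pm=1$, define the cap functor
$$\cap^\pm_{rs}=\mathsf E^\pm\mathsf m_s^\pm\mathsf m_r^\pm .$$

**Proposition 6.1.** Suppose the datum is bounded and $w_+=1$. There are quasi-isomorphisms, natural in the curved complex $X$,
$$\operatorname{Mor}(X,D(H^\cup)\otimes W_0)\to\operatorname{Mor}(\cap^+_{rs}X,D(H)\otimes W_0),$$
$$\operatorname{Mor}(D(H^\cup)\otimes W_0,X)\to\operatorname{Mor}(D(H)\otimes W_0,\cap^+_{rs}X).$$
The same holds for $\cap^-_{rs}$ when $w_-=1$.

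*Proof.* Put $Y=D(H^\cup)$. Temporarily regard $v_r,v_s$ as indeterminates $\alpha,\beta$. By Lemma 5.1(b), the differential of $\mathsf m_r^+Y$ satisfies
$$d\delta+\delta^2=\alpha\Omega_++\alpha\beta+(\text{terms independent of }\alpha).$$
The category no longer depends on $\alpha$. So the derivative $h$ of $\delta$ with respect to $\alpha$ satisfies $\partial h=\Omega_++\beta$.

Each term of $h$ either has type 2 and is divisible by $\beta$, or has type 3 or 5 and passes $s$ upward. This has two consequences, once we restore the weights.

First, $h$ satisfies the hypothesis of Proposition 4.3 at the point $s$. Put $X'=\mathsf m_s^+\mathsf m_r^+X$ and $Z=\mathsf m_s^+\mathsf m_r^+Y$. Applying that proposition at $r$ and then at $s$ gives a quasi-isomorphism $\operatorname{Mor}(X,Y)\to\operatorname{Mor}(X',Z)$.

Second, $\mathsf m_s^+(h)/\beta$ is a null-homotopy of $\Omega_++1$ on $Z$. So the cone of $\Omega_++1$ on $Z$ is $Z\otimes W_0$.

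By Lemma 3.1(d), the sequence
$$0\to\operatorname{Mor}(X',Z)\xrightarrow{\Omega_++1}\operatorname{Mor}(X',Z)\to\operatorname{Mor}(\cap^+_{rs}X,\mathsf E^+Z)\to0$$
is exact. It therefore gives a natural quasi-isomorphism
$$\operatorname{Mor}(X',Z\otimes W_0)\to\operatorname{Mor}(\cap^+_{rs}X,\mathsf E^+Z).$$
Finally, $\mathsf E^+Z\simeq D(H)\otimes W_0$ by Lemma 5.3(b). The second quasi-isomorphism has the same proof with source and target exchanged. ∎

## 7. Proof of Theorem A

Consider balanced grids with bounded datum and all $v_p\in\{U,V\}$. For two such grids with the same datum, write $H\sim H'$ if
$$D(H)\otimes W^{e(H')}\simeq D(H')\otimes W^{e(H)}.$$
This is an equivalence relation by Lemma 2.1(b).

A row containing two points of $P$ can be *split* by reversing Lemma 5.3(a). So each class has a representative with at most one point in each row. Such a representative has a line in every gap.

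### Operations on classes

When $w_\pm=1$, the functors $\mathsf m_r^\pm$ and $\cap_{rs}^\pm$ act on classes. Here $r,s$ may be any two points of different weights. By Proposition 4.3, **$\mathsf m_r^\pm$ is injective on classes.**

Suppose $w_+=1$ or $w_-=1$, and choose a gap. Define $\cup_{rs}$ by forming $H^\cup$ at any line in that gap. Proposition 6.1, the Yoneda lemma and Lemma 2.1(b) show that the result depends only on the class of $H$, the gap, and the order of the new points.

The following properties hold wherever the operations are defined.

**(i)** A $+$ operation commutes with a $-$ operation on other points. A cup commutes with operations not involving its new points, and with any cup beside it. Indeed, for suitable representatives the two orders produce the same grid.

Define the *transport* $\tau^\pm_{r\to r'}=\cap^\pm_{rt}\cup_{tr'}$, where the auxiliary point $t$ lies on either side of $r'$. It replaces $r$ by a point $r'$ of the same weight.

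**(ii)** Transport into a gap adjacent to $r$ is the identity. To see this, double the line bounding the row of $r$ and apply Lemma 5.3(a).

**(iii)** If $r,s$ are adjacent, then $\cap^+_{rs}=\cap^-_{rs}$. Insert a cup so that the points occur in the order $r,s',r',s$. By (i),
$$\cap^+_{rs'}\cap^-_{r's}\cup_{s'r'}=\cap^-_{r's}\cap^+_{rs'}\cup_{s'r'}.$$
By (ii), the left side is $\cap^+_{rs}$ and the right side is $\cap^-_{rs}$.

**(iv)** If $r,s$ are adjacent, then moving $r$ past $s$ by $\tau^+$ equals moving $s$ past $r$ by $\tau^-$. With the order $r,s',r',s$, property (i) gives
$$\tau^+_{r\to r'}\tau^-_{s\to s'}=\tau^-_{s\to s'}\tau^+_{r\to r'}.$$
On each side, the transport performed first is trivial by (ii).

Call the operation in (iv) $\sigma_{r/s}$, the crossing of $r$ over $s$. We keep the names of the points as they move.

**(v)** We have $\mathsf m_r^+\sigma_{r/s}=\mathsf m_r^+$ and $\mathsf m_s^-\sigma_{r/s}=\mathsf m_s^-$. For the first identity, write $\sigma_{r/s}$ as $\tau^-$ and commute it with $\mathsf m_r^+$. Once $r$ is erased, this transport is trivial by (ii). The second identity is symmetric.

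### Invariance and locality

Take a Morse diagram of $T$ that begins with one cup and has no later empty level. Start with $G_1$, with two points in its row. Apply the operations $\cup$, $\cap$ and $\sigma$ prescribed by the diagram. We say that the grids in the resulting class *present* $T$.

We check the moves (T).

* **Distant pieces.** By (iii) and (iv), caps and crossings each have a $+$ form and a $-$ form. So distant pieces commute by (i).
* **Zigzags.** This is (ii).
* **Reidemeister II and III.** Let $r$ be the top strand, and apply the injective map $\mathsf m_r^+$. It absorbs all crossings involving $r$, by (v). It commutes with the remaining crossing, if there is one, written in its $-$ form. The two sides become equal.
* **Cap slides and twists.** The cap $\cap_{rt}^\pm$ factors through both $\mathsf m_r^\pm$ and $\mathsf m_t^\pm$. By (v), $\cap^+_{rt}$ absorbs a crossing in which $r$ or $t$ passes over. Likewise $\cap^-_{rt}$ absorbs one in which $r$ or $t$ passes under. This gives both moves.

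It remains to handle the initial cup. Append a zigzag to the first endpoint of $T$, and commute its cup back until it directly follows the initial cup. These two cups give $G_2$ in either order, so we may regard the new one as initial.

The diagram now has the form $(\mathrm{id}\otimes T')\circ\cup$, where $T'$ is $T$ with its first endpoint bent down. The isotopy class of $T'$ is determined by that of $T$. Moves on $T'$ leave the initial cup fixed and create no empty level. This proves part 1. Part 2 holds because all the operations are defined on classes.

### Tangles with two ends

Perform the construction using the $+$ forms of caps and crossings. Split each cup as soon as it is created, placing the new inner column furthest left.

Mark squares of weight $U$ by $O$ and squares of weight $V$ by $X$. Join the markings in each column and in each row, with vertical segments passing over horizontal ones. Join a lone marking in a row to the left boundary. Read from right to left, this picture is the given tangle: each cup, cap and crossing is drawn by the columns just added.

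If $T$ has two ends, then $k=0$. Gluing the boundary columns gives a grid diagram of size $e(H)+1$ for the closure $L$ of $T$. By (G2),
$$D(H)\simeq CFL(L)\otimes W^{e(H)+1-\ell}.\tag{7.1}$$
By Lemma 2.1(b), this holds for every grid in the class.

### Gluing

We induct on the length of a Morse diagram of $T_1$. By cancellation, we may replace $H_1$ and $H_2$ by equivalent grids.

If $T_1$ is a single cup, then $D(G_1)=R$, and the claim is (7.1).

Otherwise write $T_1=S\circ T_1'$ with $S$ elementary. Then
$$\overline T_1\cup T_2=\overline{T_1'}\cup(\overline S\circ T_2).$$

If $S$ is a cup or a cap, Proposition 6.1 identifies the morphism complexes of these two decompositions after tensoring with $W_0$. The quantity $e(H_1)+e(H_2)+n$ is the same for both.

If $S$ is a crossing with top strand $r$, apply $\mathsf m_r^+$ to both arguments. By Proposition 4.3, this does not change the morphism complexes. By (v), the two decompositions then give the same pair of classes. So their morphism complexes agree after the normalization by powers of $W$.

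In each case, induction gives the desired formula after tensoring with a nonzero finite-dimensional vector space. In particular, $\operatorname{Mor}(D(H_1),D(H_2))$ is a homotopy summand of a finitely generated free complex. Lemma 2.1(b), with $k=0$, removes the extra factor. This proves part 3. ∎

## 8. Proof of Theorem B

Take $w_\pm=1$ and $n\ge2$, since the case $n=1$ is trivial. Let $Y$ be any curved complex.

**Reduction.** We first remove the generators having two points in one gap. On each such generator choose a simple crossing inside that gap, and let $\psi$ be the sum of these crossings. Then $\psi^2=0$, and $d\psi$ is the projection onto those generators.

The endomorphism $\psi\delta$ has degree zero, and its powers have growing crossing number. So it is nilpotent by Lemma 2.1(a). By the perturbation lemma with curvature [Ho], $Y$ is homotopy equivalent to the remaining generators, with differential the corresponding block of $\delta(1+\psi\delta)^{-1}$. Assume from now on that $Y$ is reduced in this way.

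**The crossing bimodule.** Let $r<s$ be adjacent points, and let $\mathcal A'$ be the category with their positions exchanged. Following the idea of Webster's braiding bimodules [We], define $B(z,x)$ for $z\in\mathcal A'$ and $x\in\mathcal A$ as the $R$-span in $\mathcal N\otimes R$ of the elements
$$\prod_pv_p^{u_p^+(f)}f,\qquad f\colon z\to x.$$
Here $u_p^+(f)$ counts the strands that start below the new position of $p$ and end above its old position.

These counts are subadditive under composition and do not increase under resolution. So $B$ is a dg bimodule, graded by (2.3). By (2.2) and its reflection, $\omega$ acts centrally on $B$. Hence $M=Y\otimes_{\mathcal A}B$ is a curved $\mathcal A'$-module.

If $x$ has no point between $r$ and $s$, then $B(-,x)=\mathcal A'(-,x)$. Otherwise let $x_-$ and $x_+$ be obtained by moving that point just below and just above both $r$ and $s$. The short moves give a sequence
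$$0\to\mathcal A'(-,x)\xrightarrow{\ i\ }\mathcal A'(-,x_-)\oplus\mathcal A'(-,x_+)\xrightarrow{\ \pi\ }B(-,x)\to0.$$
As a sequence of $R$-modules it is a direct sum over diagrams. The strand ending at the middle point starts below, between or above the two marked points. In these three cases the pair $(i;\pi)$ is
$$\big((v_s,1);(1,v_s)\big),\qquad\big((1,1);(1,1)\big),\qquad\big((1,v_r);(v_r,1)\big).$$
So the sequence is exact.

**The new curved complex.** Summing over the generators of $Y$ gives an exact sequence of graded modules
$$0\to Q_1\xrightarrow{\ i\ }Q_0\xrightarrow{\ \pi\ }M\to0,$$
where $Q_0$ and $Q_1$ are finite sums of representable modules. Lift the differential of $M$ to a derivation $\partial_0$ of $Q_0$. Define $\partial_1$ and $h$ by $i\partial_1=\partial_0i$ and $ih=\partial_0^2+\omega$. Since $i$ is injective, the operator
$$\begin{pmatrix}\partial_0&i\\h&\partial_1\end{pmatrix}$$
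on $Q_0\oplus Q_1$ squares to $\omega$. It defines a curved complex $\mathsf BY$ with at most three times as many generators as $Y$.

After $s$ is merged, the old and new categories are identified by sliding $r$. The map $\pi$ induces a closed morphism $\mathsf m_s^+\mathsf BY\to\mathsf m_s^+Y$. The components $x\to x_-$ of $i$ and $x_+\to x$ of $\pi$ become isomorphisms. So this morphism is split surjective with contractible kernel, and
$$\mathsf m_s^+\mathsf BY\simeq\mathsf m_s^+Y.$$

Suppose $Y\otimes W^{e(H)}\simeq D(H)$, and let $H'$ represent $\sigma_{s/r}H$. Property (v), Proposition 4.3 and cancellation give
$$\mathsf BY\otimes W^{e(H')}\simeq D(H').$$

For the opposite crossing, use the duality $Y\mapsto Y^\vee$ induced by $[f]\mapsto[f^{-1}]$. It exchanges $\mathsf m^+$ and $\mathsf m^-$. So $(\mathsf B(Y^\vee))^\vee$ computes $\sigma_{r/s}$, by the same argument with $\mathsf m_s^-$.

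**Plats.** Start with $D_n$, which represents $n$ cups and has $n$ generators. Apply the $c$ crossing operations, and then $n-1$ caps. The caps multiply the number of generators by $(n-1)!$. The result is a free $R$-complex of rank at most $3^c\,n!$. By (7.1) and cancellation, it is homotopy equivalent to $CFL(L)\otimes W^{n-\ell}$. ∎
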